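\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathscr L}
\newcommand{\KK}{\mathcal K}
\newcommand{\dv}{\operatorname{div}_v}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Regularity for the Vlasov--Poisson--Fokker--Planck system]{Regularity of weak solutions to the Vlasov--Poisson--Fokker--Planck system beyond the scaling threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every renormalized solution to the three-dimensional Vlasov--Poisson--Fokker--Planck system which lies in $L^{3/2}$, and has finite mass, first velocity moment and entropy dissipation, is a classical solution for positive times. The solution may be large, its energy may be infinite, and the force may have either sign. If the diffusion matrix is only measurable, the solution and its force field become bounded, and the H\"older estimate and the Harnack inequality hold. The exponent $3/2$ lies below the scaling-critical exponent $12/7$, and we show that it is optimal for gravitational forces. The proof is a De Giorgi iteration in which Serre's compensated integrability replaces the hypoelliptic gain of integrability.
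\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the regularity of non-negative weak solutions to a Kolmogorov equation whose unbounded lower order coefficient is generated by the solution itself:
\begin{equation}\label{eq}
\LL f:=Yf+\dv\big(Ef-A\nabla_vf\big)=0,\qquad Y:=\partial_t+v\cdot\nabla_x,
\end{equation}
where $(t,x,v)\in(0,T)\times\R^3\times\R^3$. We write $\rho[g]=\int g\,dv$ and $\rho=\rho[f]$. Given $0<\lambda\le\Lambda$, our structural assumptions are the following.

\medskip
\begin{itemize}
\item[\textbf{(H1)}] The matrix $A=A(t,x,v)$ is symmetric and measurable, and $\lambda|\xi|^2\le A\xi\cdot\xi\le\Lambda|\xi|^2$ for all $\xi\in\R^3$.
\medskip
\item[\textbf{(H2)}] The force is $E(t,\cdot)=\KK(t,\cdot)*\rho(t,\cdot)$, where the kernel $\KK$ is measurable and $|\KK(t,x)|\le\Lambda|x|^{-2}$.
\end{itemize}
\medskip

The choice $A=\mathbb I$, $\KK=\pm x/(4\pi|x|^3)$ gives the Vlasov--Poisson--Fokker--Planck system. The plus sign describes a plasma and the minus sign a self-gravitating gas.

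This system is a standard motivation for the De Giorgi--Nash--Moser theory of Kolmogorov operators with integrable lower order terms \cite{APR,AR}. The linear theory, however, does not reach its weak solutions. The homogeneous dimension of \eqref{eq} is $14$, so the hypothesis of Anceschi and Rebucci \cite{AR} asks for $E\in L^q$ with $q>21/2$. The energy estimate gives only $E\in L^\infty_tL^{15/4}_x$, even when $f$ is bounded. For the solutions considered below we start from $E\in L^\infty_tL^2_x$. We close this gap by using the relation between $E$ and $f$.

\subsection{Main results}
For $0\le s<T$ we set $S_s=(s,T)\times\R^6$. The product $Ef$ is not known in advance to be locally integrable, so we write the equation for bounded functions of $f$.

\begin{definition}\label{def}
A function $f\ge0$ on $S_0$ is a weak solution to \eqref{eq} if the following conditions hold.
\begin{itemize}
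\item[(a)] The mass $\int f(t)\,dx\,dv$ is a.e.\ constant in $t$, and for some $M<\infty$
\[
\esssup_{0<t<T}\int_{\R^6}\big((1+|v|)f+f^{3/2}\big)+\int_{S_0}\big|\nabla_v\sqrt f\big|^2\le M .
\]
\item[(b)] For every concave $\beta\in C^2([0,\infty))$ with $\beta(0)=0$ and $\beta'$ compactly supported,
\[
\LL\beta(f)\ge-\lambda\,\beta''(f)\,|\nabla_vf|^2\qquad\text{in }\mathcal D'(S_0).
\]
\end{itemize}
\end{definition}

Throughout, $\LL$ is the linear operator built with the field $E$ of $f$. Renormalized solutions in the sense of DiPerna and Lions \cite{DL} satisfy (b), even if they have a non-negative defect measure. We measure the tail of $f$ by
\begin{equation}\label{tail}
\tau(K,s):=\esssup_{s<t<T}\int_{\R^6}(f-K)_+^{3/2}.
\end{equation}
We shall see that $\tau(K,0)\to0$ as $K\to\infty$ for every weak solution.

\begin{theorem}[Boundedness]\label{thm-bound}
Let $f$ be a weak solution to \eqref{eq} under \textbf{(H1)}--\textbf{(H2)}, and let $t_*\in(0,T)$. Then
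\[
\|f\|_{L^\infty(S_{t_*})}+\|E\|_{L^\infty((t_*,T)\times\R^3)}\le C .
\]
The constant $C$ depends only on $\lambda,\Lambda,T,M,t_*$ and on the rate at which $\tau(K,0)$ tends to zero. In particular, it is uniform on bounded subsets of $L^\infty_tL^p_{x,v}$ when $p>3/2$.
\end{theorem}

The linear theory then applies. For $z_0=(t_0,x_0,v_0)$, let $\mathcal Q_r(z_0)$ be the set where $t_0-r^2<t\le t_0$, $|x-x_0-(t-t_0)v_0|<r^3$ and $|v-v_0|<r$.

\begin{theorem}[H\"older regularity and Harnack inequality]\label{thm-harnack}
There are $\alpha_0,\omega,\vartheta\in(0,1)$ and $C_H>1$, depending only on $\lambda$ and $\Lambda$, with the following property. Every weak solution is locally $\alpha_0$-H\"older continuous in $S_0$, and
\[
\sup_{\mathcal Q_{\omega r}(z_-)}f\le C_H\inf_{\mathcal Q_{\omega r}(z_0)}f,\qquad z_-=(t_0-\vartheta r^2,\,x_0-\vartheta r^2v_0,\,v_0),
\]
whenever $\mathcal Q_r(z_0)\subset S_{t_*}$ and $r\le\Lambda/C$, with $C$ as in Theorem \ref{thm-bound}.
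\end{theorem}

\begin{theorem}[Smoothness]\label{thm-smooth}
Assume in addition that $A$ depends only on $t$. Then all the $(x,v)$-derivatives of $f$, $\rho$ and $E$ are bounded for $t_*<t<T$. If $A$ and $\KK$ are continuous in $t$, then $f$ is a classical solution for $t>0$.
\end{theorem}

Weak solutions exist for large data, and the exponent $3/2$ cannot be lowered.

\begin{theorem}[Existence]\label{thm-exist}
Assume \textbf{(H1)}--\textbf{(H2)}, with $T$ arbitrary. Let $0\le f_0\in L^{3/2}(\R^6)$ satisfy $(1+|x|+|v|)f_0\in L^1(\R^6)$. Then there is a weak solution with $f(t)\to f_0$ in $L^{3/2}$ as $t\to0$.
\end{theorem}

\begin{theorem}[Optimality]\label{thm-sharp}
Let $A=\mathbb I$, $\KK=-x/(4\pi|x|^3)$ and $T>0$. There is a function $f$ of finite kinetic energy with the following properties. For every $1<p<3/2$ it satisfies Definition \ref{def} with $f^p$ in place of $f^{3/2}$. For every $t\in[0,T]$ we have $f(t)\notin L^\infty(\R^6)$.
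\end{theorem}

\begin{remark}\upshape
A friction term $\gamma\dv(vf)$ on the right-hand side of \eqref{eq} is covered by a change of variables. The function $e^{-3\gamma t}f(t,x,e^{-\gamma t}v)$, in the time variable $(1-e^{-\gamma t})/\gamma$, solves \eqref{eq} with $A$ multiplied by $e^{3\gamma t}$ and $\KK$ by $e^{2\gamma t}$.
\end{remark}

\begin{remark}\upshape
We do not prove uniqueness, and we do not know the optimal exponent for repulsive forces. The peaks of the solution in Theorem \ref{thm-sharp} escape to spatial infinity. Its building blocks show that interior $L^\infty$ estimates in terms of $L^p$ norms also fail for $p\le3/2$. In particular, the dependence on $\tau$ in Theorem \ref{thm-bound} cannot be removed.
\end{remark}

\subsection{Comparison with earlier work and plan of the paper}
For Kolmogorov equations with measurable coefficients, local boundedness is due to Pascucci and Polidoro \cite{PP}, H\"older continuity to Wang and Zhang \cite{WZ}, and the Harnack inequality to Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. Unbounded lower order terms are treated in \cite{APR,AR}, and Auscher \cite{Au} constructs fundamental solutions when these terms are scaling-critical. Chen and Ren \cite{CR} prove local boundedness for some supercritical divergence-free drifts. For a force in $L^\infty_tL^q_x$, their condition is $q>27/4$.

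For the nonlinear system, global weak and renormalized solutions with $L^p$ data go back to \cite{DL,CS1}. Bouchut \cite{B1,B2}, building on Lions and Perthame \cite{LP}, proved global regularity and smoothing for bounded data with velocity moments of order greater than six. Castella \cite{Ca} considered data of infinite kinetic energy. Carrillo and Soler \cite{CS2} treated singular data in Morrey spaces by a perturbative method. The system is invariant under
\[
f\mapsto r^7f(r^2t,r^3x,rv),
\]
which preserves the norm of $L^{12/7}(\R^6)$. Thus $L^{3/2}$ is supercritical, and at small scales the force is not a perturbation of the diffusion. We know of no earlier smoothing theorem for this system with large data in a supercritical Lebesgue space.

Our main external tool is the compensated integrability theorem of Serre \cite{S1}, who applied it to kinetic equations in \cite{S1,S2}. The work closest to ours in method is that of Wang \cite{W}. There Serre's theorem is applied to the Vlasov--Poisson system, with the force regarded as the divergence of the mass--momentum tensor, to obtain a space-time density estimate. Lemma \ref{disp} below uses the same idea in a form localized in time and velocity.

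We apply that lemma to truncations of $f$. If a level set is thin in the velocity directions, diffusion destroys it quickly. If it is thick in those directions, transport disperses it unless the force confines it. The force measured in $L^3_x$ decides which happens, and $L^3$ is the Sobolev exponent of $L^{3/2}$.

Section \ref{sec-pre} collects the basic tools. In Section \ref{sec-dens} we estimate $\rho$, and hence $E$, in terms of the tail $\tau$. In Section \ref{sec-bdd} we prove that $f$ is bounded. In Section \ref{sec-main} we bound the force by duality and prove Theorems \ref{thm-bound}--\ref{thm-smooth}. Theorems \ref{thm-exist} and \ref{thm-sharp} are proved in Appendices \ref{app-ex} and \ref{app-sharp}.

\section{Preliminaries}\label{sec-pre}

We fix a smooth, radially non-increasing function $\chi:\R^3\to[0,1]$, equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$. We write $a\wedge b=\min(a,b)$, and $L^pL^q$ for $L^p_tL^q_x$. We often use the Hardy--Littlewood--Sobolev inequality
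\begin{equation}\label{hls}
\big\||x|^{-2}*h\big\|_{L^q(\R^3)}\le C\|h\|_{L^p(\R^3)},\qquad \frac1q=\frac1p-\frac13,\quad 1<p<3 .
\end{equation}

Let $f$ be a weak solution. By the Cauchy--Schwarz inequality, $\|\nabla_vf\|_{L^1(S_0)}\le2\sqrt T M$. For every $R>0$ we have $\rho\le CR\|f\|_{L^{3/2}_v}+R^{-1}\int|v|f\,dv$. Optimizing in $R$ gives $\rho^2\le C\|f\|_{L^{3/2}_v}\int|v|f\,dv$. Hence $\rho\in L^\infty L^{6/5}$, and by \eqref{hls}
\begin{equation}\label{E2}
\|E\|_{L^\infty L^2}\le C(\Lambda,M).
\end{equation}

\begin{lemma}\label{trunc}
For $k\ge0$, the distribution $\mu_k:=\LL(f\wedge k)$ is a non-negative measure. The function $t\mapsto\int(f(t)-k)_+$ agrees a.e.\ with a non-increasing, right-continuous function $m(k,t)$. For $0\le s<T$ and $\ell>k$,
\begin{equation}\label{cacc}
\mu_k(S_s)\le m(k,s),\qquad \lambda\int_{S_s\cap\{k<f<\ell\}}|\nabla_vf|^2\le(\ell-k)\,m(k,s).
\end{equation}
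\end{lemma}

\begin{proof}
Approximating $z\wedge k$ by functions admissible in (b) gives $\mu_k\ge0$. Test $\mu_k$ with $\eta(t)\chi(x/R')\chi(v/R)$, where $\eta\in C_c^\infty(0,T)$. Let $R'\to\infty$ and then $R\to\infty$. The errors coming from transport and diffusion vanish, because $|v|f$ and $\nabla_vf$ are integrable.

The function $\int_{R\le|v|\le2R}(f\wedge k)\,dv$ is at most $CkR^3$, and its $L^1_x$ norm is at most $R^{-1}\int_{|v|\ge R}|v|f$. So the error coming from the force is bounded by
\[
C\int_0^T\|E(t)\|_2\Big(k\int_{|v|\ge R}|v|f(t)\Big)^{1/2}dt,
\]
which also tends to zero. Since the mass is constant,
\[
\mu_k(dt\times\R^6)=\frac d{dt}\int f\wedge k=-\frac d{dt}\int(f-k)_+ .
\]
This proves the monotonicity and the first bound in \eqref{cacc}.

By approximation, (b) also holds for $\beta(z)=\int_k^\ell(z\wedge y)\,dy$. For this function $-\beta''=\mathbf 1_{(k,\ell)}$ and $\LL\beta(f)=\int_k^\ell\mu_y\,dy$. The second bound follows.
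\end{proof}

Clearly $m(k,s)\le Mk^{-1/2}$. The identity $z_+^{3/2}=\frac34\int_0^\infty y^{-1/2}(z-y)_+\,dy$ and monotone convergence give
\begin{equation}\label{taum}
\tau(K,s)=\frac34\int_0^\infty y^{-1/2}\,m(K+y,s)\,dy .
\end{equation}
Hence $\tau(K,t)=\int(f(t)-K)_+^{3/2}$ for a.e.\ $t$. By dominated convergence, $\tau(K,0)\to0$ as $K\to\infty$.

We localize in velocity by the following identity. If $\LL u=\nu$, $H=A\nabla_vu-Eu$ and $\zeta=\zeta(v)$ is smooth, then
\begin{equation}\label{leib}
Y(\zeta u)=\zeta\nu-H\cdot\nabla\zeta+\dv(\zeta H).
\end{equation}

The next result is \cite[Theorem 2.3]{S1} in its whole-space form; see also \cite{S2} and \cite[Theorem 3.1]{W}.

\begin{theorem}[Serre]\label{serre}
Let $\mathcal T\in L^1(\R^4)$ take values in the positive semidefinite symmetric $4\times4$ matrices. Assume that its row-wise divergence is a finite measure. Then
\[
\int_{\R^4}(\det\mathcal T)^{1/3}\le C\,|\operatorname{Div}\mathcal T|(\R^4)^{4/3}.
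\]
\end{theorem}

\begin{lemma}\label{disp}
Let $0\le g\le K$ on $S_s$ and $Yg=\nu+\dv F$, where $\nu$ is a finite measure and $F\in L^1$. Assume that $g,\nu,F$ are supported in $\{|v-v_0|\le V\}$, and that $w(t)=\|g(t)\|_1$ has finite essential supremum $\overline w$. Let $\underline w$ be its essential infimum. Suppose that
\[
V|\nu|(dt\times\R^6)+\|F(t)\|_1\,dt\le D_0(dt)+D_1(t)\,dt,
\]
where $D_0\ge0$ is a finite measure and $D_1\ge0$ is integrable. Then, with an absolute constant $C$,
\[
\int_s^T\!\!\int_{\R^3}\rho[g]^2\le CK^{2/3}\Big(\overline w^{1/3}\big(V\underline w+D_0((s,T))\big)+\int_s^Tw^{1/3}D_1\,dt\Big).
\]
\end{lemma}

\begin{proof}
Replacing $g$ by $K^{-1}g(t,Vx+tv_0,Vv+v_0)$, we may assume $K=V=1$ and $v_0=0$. Set
\[
\mathcal T=\int(1,v)\otimes(1,v)\,g\,dv,\qquad\text{so that}\qquad \operatorname{Div}_{t,x}\mathcal T=\int(1,v)\,\nu(dv)-\Big(0,\int F\,dv\Big).
\]
Where $\rho[g]>0$ we have $\det\mathcal T=\rho[g]\det\Pi$. Here $\Pi=\int(v-\bar v)\otimes(v-\bar v)\,g\,dv$ and $\bar v$ is the mean velocity. Choose a matrix $U$ with $\det U=1$ and $U\Pi U^T=(\det\Pi)^{1/3}\mathbb I$. Since $0\le g\le1$,
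\[
3(\det\Pi)^{1/3}=\int|U(v-\bar v)|^2g\,dv\ge c\,\rho[g]^{5/3}.
\]
Therefore $(\det\mathcal T)^{1/3}\ge c\,\rho[g]^2$.

Suppose first that everything is smooth in $t$, and let $D(t)$ be the density of $D_0+D_1\,dt$. Then $|w'|\le D$. Theorem \ref{serre}, applied to $\mathbf 1_{(a,b)}(t)\mathcal T$, gives
\begin{equation}\label{slab}
\int_a^b\!\!\int\rho[g]^2\le C\Big(w(a)+w(b)+\int_a^bD\Big)^{4/3}.
\end{equation}
Let $\delta>0$ and $\widetilde w=w+\delta$. Starting from $t_0=s$, choose $t_{i+1}$ so that $\int_{t_i}^{t_{i+1}}D=\widetilde w(t_i)/2$, for as long as this is possible. This produces finitely many intervals, followed by a last, incomplete one. On each of them $\widetilde w$ stays between $\widetilde w(t_i)/2$ and $3\widetilde w(t_i)/2$.

On a complete interval, the right-hand side of \eqref{slab} is at most $C\int_{t_i}^{t_{i+1}}\widetilde w^{1/3}D$. On the last interval it is at most
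\[
C\sup\widetilde w^{4/3}\le C\inf\widetilde w^{4/3}+C\int_s^T\widetilde w^{1/3}D .
\]
Summing and letting $\delta\to0$, we obtain $\iint\rho[g]^2\le C\underline w^{4/3}+C\int w^{1/3}D$.

In general, apply this to mollifications of $g$ in time, on slightly smaller intervals. In the term containing $D_0$, bound $w$ by $\overline w$. The term containing $D_1$ converges, since the mollifications of $w$ converge boundedly a.e.\ and those of $D_1$ converge in $L^1$. Fatou's lemma completes the proof.
\end{proof}

Finally we record an estimate for the fundamental solution, which we use in the manner of \cite{PP}. Let $P_j$, $j\ge0$, be inhomogeneous Littlewood--Paley projections on $\R^6$ with radial symbols. We use the same profiles and notation on $\R^3_x$, so that $P_j\rho[g]=\rho[P_jg]$.

\begin{lemma}\label{duh}
Let $A=A(t)$ satisfy \textbf{(H1)}. Let $g\in L^\infty_tL^1_{x,v}$ be continuous from $[s,T)$ to $\mathcal D'$, and suppose that $Yg-\dv(A\nabla_vg)=\dv F$ with $F\in L^1(S_s)$. Then, for all real $n\ge0$,
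\[
\|P_jg(t)\|_1\le \frac{C_n\|g(s)\|_1}{\big(2^j(t-s)^{3/2}\big)^{n}}+\int_s^t\gamma_j(t-t')\sum_{|i-j|\le n_0}\|P_iF(t')\|_1\,dt',
\]
where $n_0=n_0(T)$, $\gamma_j\ge0$ and $\int_0^T\gamma_j\le C2^{-j/3}$.
\end{lemma}

\begin{proof}
Over a time interval of length $h$, the propagator is the shear $g\mapsto g(x-hv,v)$ followed by convolution with a Gaussian $\Gamma$. The covariance of $\Gamma$ is comparable to $\operatorname{diag}(h^3\mathbb I,h\mathbb I)$. The shear changes frequencies by a bounded factor and turns $\nabla_v$ into $\nabla_v+h\nabla_x$. Moreover $\|P_j\Gamma\|_1\le C_n(2^jh^{3/2})^{-n}$, and
\[
\|P_j(\nabla_v+h\nabla_x)\Gamma\|_1\le Ch^{-1/2}\min\big(1,2^{-j}h^{-3/2}\big)=:\gamma_j(h).
\]
The claim follows from Duhamel's formula.
\end{proof}

\section{Density estimates for weak solutions}\label{sec-dens}

Lemma \ref{disp} needs a bounded function with bounded velocities. We therefore cut $f$ into pieces in which the size of $f$ and the size of $|v|^2$ are truncated together.

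\subsection{A dyadic decomposition}
Fix $\kappa\ge0$, $s\in[0,T)$ and $N>0$, and set
\[
u=(f-\kappa)_+,\qquad M_1=\esssup_t\int|v|f,\qquad \Theta=\tau(\kappa,s)+M_1/N .
\]
For $k\in\Z$ let $V_k=2^kN$ and $\chi_k(v)=\chi(v/V_k)$. Define
\[
G_k=\chi_k\,(u\wedge4^k),\qquad g_k=G_k-G_{k-1},\qquad \rho_k=\rho[g_k].
\]
Then $0\le g_k\le4^k$, $g_k$ vanishes for $|v|>2V_k$, and $\sum_kg_k=u$. We also put
\[
a_k(t)=2^k\|\rho_k(t)\|_1,\qquad b_k(t)=2^{-k}\|\rho_k(t)\|_2^2,\qquad J_k=\int_s^T\!\!\int\rho_k|E| .
\]
Each $J_k$ is finite by \eqref{E2}.

\begin{lemma}\label{pieces}
For a.e.\ $t>s$ we have $\sum_ka_k(t)\le2\Theta$. Moreover, with $C=C(\Lambda)$,
\begin{equation}\label{bk}
\int_s^Tb_k\,dt\le C\Theta^{1/3}\big(d_k+J_{k-1}+J_k+J_{k+1}\big),
\end{equation}
where the numbers $d_k\ge0$ satisfy
\[
\sum_kd_k\le C\Big(N\Theta+\|\nabla_vf\|_{L^1(S_0)}+\int_{S_0}|v|\,d\mu_\kappa\Big).
\]
\end{lemma}

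\begin{proof}
The function $g_k$ vanishes where both $u\le4^{k-1}$ and $|v|\le V_{k-1}$. Hence $2^kg_k\le2(u^{1/2}+|v|/N)g_k$. Summing and integrating gives the first claim.

We have $\LL(u\wedge4^k)=\mu_{\kappa+4^k}-\mu_\kappa$. Let $H_k=A\nabla_v(u\wedge4^k)-E(u\wedge4^k)$. By \eqref{leib}, $Yg_k=\nu_k+\dv F_k$, where
\begin{align*}
\nu_k&=\chi_k\mu_{\kappa+4^k}-\chi_{k-1}\mu_{\kappa+4^{k-1}}-(\chi_k-\chi_{k-1})\mu_\kappa-H_k\cdot\nabla\chi_k+H_{k-1}\cdot\nabla\chi_{k-1},\\
F_k&=\big(\chi_k\mathbf 1_{\{u<4^k\}}-\chi_{k-1}\mathbf 1_{\{u<4^{k-1}\}}\big)A\nabla_vu-Eg_k .
\end{align*}
Apply Lemma \ref{disp} with $K=4^k$, $V=2V_k$ and $\overline w\le2^{1-k}\Theta$. The powers of $2^k$ cancel, and we get
\[
\int_s^Tb_k\,dt\le C\Theta^{1/3}\big(V_k\underline w_k+V_k|\nu_k|(S_s)+\|F_k\|_1\big),
\]
where $\underline w_k$ is the essential infimum of $\|g_k(t)\|_1$. We estimate the terms on the right.
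\begin{itemize}
\item By the first claim, $\sum_kV_k\underline w_k\le2N\Theta$.
\item By \eqref{cacc} and \eqref{taum}, $\sum_kV_k\,\mu_{\kappa+4^k}(S_s)\le N\sum_k2^km(\kappa+4^k,s)\le CN\Theta$.
\item Since $\sum_kV_k(\chi_k-\chi_{k-1})\le2|v|$, the terms with $\mu_\kappa$ add up to at most $2\int|v|\,d\mu_\kappa$.
\item The function $V_k|\nabla\chi_k|$ is bounded and supported in $\{V_k\le|v|\le V_{k+1}\}$. On this annulus $u\wedge4^k\le G_{k+1}=g_k+g_{k+1}$. So $V_k\|H_k\cdot\nabla\chi_k\|_1$ is at most $C(J_k+J_{k+1})$ plus $C$ times the integral of $|\nabla_vf|$ over the annulus.
\item The coefficients of $A\nabla_vu$ in the $F_k$ are non-negative and add up to at most $1$. The remaining part of $\|F_k\|_1$ is $J_k$.
\end{itemize}
Collecting in $d_k$ the terms that do not contain $E$ proves \eqref{bk}.
\end{proof}

\subsection{Integrability of the force term}

\begin{proposition}\label{impulse}
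Every weak solution satisfies
\[
I:=M_1+\|\nabla_vf\|_{L^1(S_0)}+\int_0^T\!\!\int\rho|E|\le C(\Lambda,T,M).
\]
Moreover $\LL f=0$ in $\mathcal D'(S_0)$, and $\int|v|\,d\mu_k\le C(\Lambda)I$ for all $k\ge0$.
\end{proposition}

\begin{proof}
Take $\kappa=s=0$ and $N=1$ above, and note that $\mu_0=0$. We have $\rho_k\le C2^{5k}$ and $\|\rho_k\|_1\le C2^{-k}$. By \eqref{E2}, $J_k\le C4^k$. Fix $n\in\mathbb N$ and put $\omega_k=\min(1,2^{-5(k-n)/2})$. Then
\[
X:=\sum_k\omega_kJ_k<\infty .
\]
Let $B(t)=\sum_k\omega_kb_k(t)$. By Lemma \ref{pieces}, $\int_0^TB\le C(1+X)$.

For $j\le k$, inequality \eqref{hls} and interpolation between $L^1$ and $L^2$ give
\[
\iint\frac{\rho_k(x)\rho_j(y)}{|x-y|^2}\,dx\,dy\le C\|\rho_k\|_{6/5}\|\rho_j\|_2\le C\,2^{-(k-j)/2}a_k^{2/3}b_k^{1/6}b_j^{1/2}.
\]
We also have $\omega_k\le\omega_j\le2^{5(k-j)/12}\omega_k^{1/6}\omega_j^{1/2}$. Writing $i=k-j$, we obtain
\[
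X\le C\int_0^T\sum_{i\ge0}2^{-i/12}\sum_ka_k^{2/3}(\omega_kb_k)^{1/6}(\omega_{k-i}b_{k-i})^{1/2}\,dt\le C\int_0^TB^{2/3}dt .
\]
The last step uses H\"older's inequality with exponents $3,6,2$ and the bound $\sum_ka_k^2\le4\Theta^2$. Hence $X\le C(1+X)^{2/3}$, so $X\le C$ uniformly in $n$. Letting $n\to\infty$ bounds $I$.

Now $Ef\in L^1$ and $\mu_k(S_0)\le Mk^{-1/2}$, so $\LL f=\lim_{k\to\infty}\mu_k=0$. For the last claim, test $\LL(f\wedge k)=\mu_k$ with $|v|\chi(v/R)$, whose gradient is bounded uniformly in $R$, and let $R\to\infty$.
\end{proof}

\subsection{High and low parts of the density}

\begin{proposition}\label{density}
Let $f$ be a weak solution.
\begin{itemize}
\item[(i)] For $\kappa\ge0$ and $0\le s<T$,
\[
\int_s^T\big\|\rho[(f-\kappa)_+]\big\|_{3/2}^3\,dt\le C(\Lambda)\,\tau(\kappa,s)^{4/3}I .
\]
\item[(ii)] For $K\ge1$, $\ \|\rho[f\wedge K]\|_{L^2((0,T)\times\R^3)}\le C(\Lambda,T,M)K^{1/4}$.
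\item[(iii)] If $f\le K$ on $S_s$, then $\|\rho\|_{L^{21/10}((s,T)\times\R^3)}\le C(\Lambda,T,M,K)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We may assume $\tau=\tau(\kappa,s)>0$. Take $N=I/\tau$, so that $\Theta\le2\tau$. Set
\[
\Psi=\sum_k2^{-k}\rho_k^2,\qquad \Phi=\sum_k2^k\rho_k .
\]
Lemma \ref{pieces} and Proposition \ref{impulse} give $\|\Phi(t)\|_1\le4\tau$ and $\int_s^T\|\Psi(t)\|_1dt\le C\tau^{1/3}I$. Pointwise we have $\rho_k\le\min(2^{k/2}\Psi^{1/2},2^{-k}\Phi)$. Summing the two geometric series gives $\rho[u]\le C(\Psi\Phi)^{1/3}$. By the Cauchy--Schwarz inequality, $\|\rho[u]\|_{3/2}^3\le C\|\Psi\|_1\|\Phi\|_1$. This proves (i).

(ii) It suffices to treat $K=4^n$. With $\kappa=s=0$ and $N=1$, write
\[
f\wedge K=G_n+\sum_{j>n}h_j,\qquad h_j=(\chi_j-\chi_{j-1})(f\wedge K).
\]
Since $\int b_k\,dt\le C$, we have $\|\rho[G_n]\|_{L^2_{t,x}}\le C\sum_{k\le n}2^{k/2}\le CK^{1/4}$.

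On the support of $h_j$, $|v|$ is comparable to $2^j$. Thus $\|h_j(t)\|_1\le C2^{-j}I$. By \eqref{leib} and Proposition \ref{impulse}, Lemma \ref{disp} applies to $h_j$ with $V=2^{j+1}$, $D_1=0$ and $D_0((0,T))\le CI$. It gives
\begin{equation}\label{annulus}
\|\rho[h_j]\|_{L^2_{t,x}}^2\le CK^{2/3}2^{-j/3}.
\end{equation}
The square roots of these bounds add up to at most $CK^{1/3}2^{-n/6}=CK^{1/4}$.

(iii) Use the same decomposition, increasing $K$ to a power of $4$. The function $\rho[G_n]$ lies in $L^2\cap L^\infty$, and $\rho[h_j]\le C8^j$. By \eqref{annulus},
\[
\iint\rho[h_j]^{21/10}\le C2^{3j/10-j/3}=C2^{-j/30}.
\]
Hence the series converges in $L^{21/10}$.
\end{proof}

\section{Boundedness of weak solutions}\label{sec-bdd}

\subsection{A level set inequality}
The next lemma plays the role of the Sobolev and Caccioppoli inequalities in the classical iteration. It is a linear statement. Its proof uses \textbf{(H1)} and the conclusions of Lemma \ref{trunc}, but not \textbf{(H2)}.

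\begin{lemma}\label{level}
Let $0\le k<\ell$, $0\le s<T$ and $w=m(k,s)/(\ell-k)$. Let $r>0$ be such that
\begin{equation}\label{cell}
\Big|\Big\{(x,v):\ f(t,x,v)>\frac{k+\ell}2,\ |v-c|\le2\Big\}\Big|\le r^3
\end{equation}
for all $c\in\Z^3$ and a.e.\ $t>s$. This holds in particular if $r^3\ge2w$. Let $3<q<\infty$ and $|E|\le E'+E''$. Then, with norms taken over $(s,T)\times\R^3$,
\[
\int_s^T|\{f(t)>\ell\}|\,dt\le C\,w\,\Omega^{2/5},\qquad \Omega:=r+\|E'\|_{L^1L^3}+r^{1-3/q}\|E''\|_{L^1L^q}.
\]
The constant $C$ depends only on $\lambda,\Lambda,q$ and an upper bound for $T$.
\end{lemma}

\begin{proof}
Let $k'=(k+\ell)/2$ and
\[
u=\frac{f\wedge\ell-f\wedge k'}{\ell-k'},\qquad \nu=\LL u=\frac{\mu_\ell-\mu_{k'}}{\ell-k'}.
\]
Then $0\le u\le1$, and $|\{u(t)>0\}|\le2w$ for a.e.\ $t>s$ by Chebyshev's inequality. Together with \eqref{cacc} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{ubounds}
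|\nu|(S_s)+\int_{S_s}\big(|\nabla_vu|^2+|\nabla_vu|+u^2\big)\le Cw .
\end{equation}

For $c\in\Z^3$ set $g_c=\chi(v-c)u$ and
\[
\sigma_c(t,x)=|\{v:g_c=1\}|,\qquad \varrho_c(t,x)=\int_{|v-c|\le2}u\,dv,\qquad w_c(t)=\|\varrho_c(t)\|_1 .
\]
The unit balls centred on $\Z^3$ cover $\R^3$. So the quantity to be estimated is at most $\sum_c\iint\sigma_c$. The balls of radius $2$ have bounded overlap, so $\sum_cw_c(t)\le Cw$.

The Sobolev inequality in $v$ gives $\sigma_c^{1/3}\le C\int|\nabla_vg_c|^2dv$. By \eqref{ubounds},
\begin{equation}\label{thin}
\sum_c\iint\sigma_c^{1/3}\le Cw .
\end{equation}

Next apply Lemma \ref{disp} to $g_c$, with $K=1$ and $V=2$. By \eqref{leib}, we may take $D_1=C\int\varrho_c|E|\,dx$. For $D_0$ we may take the time marginal of $C(|\nu|+|\nabla_vu|)$ restricted to $\{|v-c|\le2\}$. Since $\varrho_c\le C$ and $w_c\le r^3$, H\"older's inequality gives
\[
w_c^{1/3}\int\varrho_c|E|\,dx\le Cw_c\big(\|E'(t)\|_3+r^{1-3/q}\|E''(t)\|_q\big).
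\]
We have $\sigma_c\le\rho[g_c]$ and $\|g_c(t)\|_1\le w_c(t)\le r^3$. Summing over $c$ and using \eqref{ubounds}, we get
\begin{equation}\label{thick}
\sum_c\iint\sigma_c^2\le Cw\,\Omega .
\end{equation}
Since $1=\frac35\cdot\frac13+\frac25\cdot2$, the lemma follows from \eqref{thin}, \eqref{thick} and H\"older's inequality.
\end{proof}

We now use \textbf{(H2)}. For $K\ge1$, take $q=6$ and
\[
E'=\Lambda|x|^{-2}*\rho[(f-K)_+],\qquad E''=\Lambda|x|^{-2}*\rho[f\wedge K].
\]
By \eqref{hls} and Proposition \ref{density}, for every $r\ge(2w)^{1/3}$ we have
\begin{equation}\label{key}
\int_s^T|\{f(t)>\ell\}|\,dt\le Cw\Big(r+r^{1/2}K^{1/4}+\tau(K,s)^{4/9}\Big)^{2/5},
\end{equation}
with $C=C(\lambda,\Lambda,T,M)$.

\subsection{The iteration}

\begin{proposition}\label{fbounded}
For every $t_*\in(0,T)$ we have $f\le L$ on $S_{t_*}$, where $L$ depends only on the quantities listed in Theorem \ref{thm-bound}.
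\end{proposition}

\begin{proof}
\emph{Step 1: the tail decays like a power.} Suppose that $K\ge1$ and $\tau(K,s)\le\e\le1/2$. Let $k\ge K\e^{-2}$ and $\ell=2k$. Then $w=m(k,s)/k\le Mk^{-3/2}$, so we may take $r=C\e K^{-1/2}$ in \eqref{key}. With $\theta=4/45$, this gives
\[
\int_s^T|\{f(t)>2k\}|\,dt\le C\e^{2\theta}\,\frac{m(k,s)}k .
\]
Multiply by $k^{1/2}$ and integrate over $k\ge K\e^{-2}$. By \eqref{taum}, $\int_K^\infty k^{-1/2}m(k,s)\,dk\le\frac43\e$. The left-hand side controls $\int_s^T\tau(2K\e^{-2},t)\,dt$. Since $\tau$ is non-increasing in both arguments,
\begin{equation}\label{rec}
(t-s)\,\tau(K\e^{-3},t)\le C_0\,\e^{1+2\theta}\qquad\text{for }s<t<T .
\end{equation}

Set $s_0=0$ and
\[
\e_{j+1}=\e_j^{1+\theta},\qquad K_{j+1}=K_j\e_j^{-3},\qquad s_{j+1}=s_j+C_0\e_j^\theta .
\]
Choose $\e_0\le1/2$ so small that $s_j\le t_*/2$ for all $j$. Then choose $K_0\ge1$ with $\tau(K_0,0)\le\e_0$. This is the only place where the rate of decay of the tail enters. By \eqref{rec} and induction, $\tau(K_j,s_j)\le\e_j$.

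We have $K_j=K_0(\e_0/\e_j)^{3/\theta}$. So for $K_j\le K<K_{j+1}$,
\[
\tau(K,t_*/2)\le\e_j=\e_{j+1}^{1/(1+\theta)}\le(K_0/K)^{\delta},\qquad \delta=\frac{\theta}{3(1+\theta)} .
\]
Consequently $\tau(K,s)\le CK^{-\delta}$ for all $K\ge1$ and $s\ge t_*/2$.

\emph{Step 2: the tail vanishes.} Let $s\ge t_*/2$ and $0\le k<\ell$. If $0<2w\le1$, use \eqref{key} with $r=(2w)^{1/3}$ and $K=1/r$, together with Step 1. Otherwise use Chebyshev's bound $|\{f(t)>\ell\}|\le w$. In both cases, for an absolute constant $\alpha\in(0,1)$,
\[
\int_s^T|\{f(t)>\ell\}|\,dt\le C\Big(\frac{m(k,s)}{\ell-k}\Big)^{1+\alpha}.
\]
Let $k'>k$ and integrate over $\ell\in(k',\infty)$. Since $m$ is non-increasing in time,
\[
m(k',t)\le\frac{C\,m(k,s)^{1+\alpha}}{(t-s)(k'-k)^\alpha}\qquad\text{for }t_*/2\le s<t<T .
\]
Put $m_n=m\big(L(1-2^{-n}),\,t_*(1-2^{-n-1})\big)$. Then $m_0\le M$ and $m_{n+1}\le C4^nL^{-\alpha}m_n^{1+\alpha}$. If $L$ is large enough, induction gives $m_n\le4^{-n/\alpha}M$. Hence $m(L,t_*)=0$.
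\end{proof}

\section{Proofs of the main results}\label{sec-main}

\subsection{Boundedness of the force}
A bound on $f$ does not bound $\rho$, because we control only one velocity moment. We must show that particles with very different velocities do not gather in a small region of space. We do this by applying Lemma \ref{level} to the adjoint equation.

By Proposition \ref{impulse}, $f$ has a representative that is continuous in time with values in $\mathcal D'(\R^6)$. We use this representative from now on.

\begin{lemma}\label{dual}
Suppose that $f\le L$ on $S_s$ and that $E\in L^1(s,T;L^q)$ for some $q\in(3,\infty)$. Then $\rho\in L^\infty(s',T;L^p)$ for all $s'>s$ and $1\le p<q/3$. The bound depends only on $\lambda,\Lambda,T,M,L,p,q,s'-s$ and $\|E\|_{L^1L^q}$.
\end{lemma}

\begin{proof}
Fix $0<\gamma<1-3/q$ and $t_1\in(s',T)$. We show that
\begin{equation}\label{goal}
\int\varphi\,\rho(t_1)\,dx\le C\delta^\gamma\qquad\text{for }\varphi\in C_c^\infty(\R^3;[0,1]),\quad\delta=\int\varphi .
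\end{equation}
This bounds $\rho(t_1)$ in weak $L^{1/(1-\gamma)}$, and interpolation with $L^1$ gives the lemma. We may assume $0<\delta\le1/2$.

Let $A_\e$ and $E_\e$ be mollifications of $A$ and $E\mathbf 1_{(s,T)}$ in all their variables, with $A$ extended by $\lambda\mathbb I$. Let $\phi$ be the smooth, rapidly decreasing solution on $[s,t_1]$ of
\[
Y\phi+E_\e\cdot\nabla_v\phi+\dv(A_\e\nabla_v\phi)=0,\qquad\phi(t_1,x,v)=\varphi(x)\chi(\delta v).
\]
The function $\psi(t,x,v)=\phi(t_1-t,x,-v)$ solves a linear equation of the form \eqref{eq} on $[0,t_1-s]$, with force $\widetilde E(t)=E_\e(t_1-t)$. It satisfies $0\le\psi\le1$ and has constant mass at most $C\delta^{-2}$. Lemmas \ref{trunc} and \ref{level} apply to it. We write $m_\psi(k,t)=\int(\psi(t)-k)_+$. All constants below are independent of $\e$.

\emph{Step 1: each velocity cell carries little mass.} Choose $a>1$ with $a\gamma<1-3/q$, and let $R=\delta^{-1/q}$. For $c\in\Z^3$ set
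\[
W(t)=\int\psi^a\,e^{-|v-c|/R}\,dx\,dv .
\]
Differentiate $W$ and absorb the mixed diffusion term by Young's inequality. Since $\int\psi^ae^{-|v-c|/R}dv\le CR^3$, we obtain
\[
W'\le CW+\frac1R\int|\widetilde E|\,\psi^ae^{-|v-c|/R}\le CW+CR^{3/q-1}\|\widetilde E(t)\|_q\,W^{1-1/q}.
\]
Also $W(0)\le C\delta R^3$. Gronwall's lemma for $W^{1/q}$ gives
\[
W\le C(\delta R^3+R^{3-q})\le C\delta^{1-3/q}.
\]
Put $\eta=\delta^\gamma$. By Chebyshev's inequality, $\psi$ satisfies \eqref{cell} for all $\ell>k\ge\eta$, with $r^3=C\delta^{1-3/q-a\gamma}$.

\emph{Step 2: almost no mass stays above a multiple of $\eta$.} Apply Lemma \ref{level} with this $r$, $E'=0$ and $E''=|\widetilde E|$. Integrate over $\ell\in(k+\eta,1)$, which costs a factor $\log(1/\eta)$. For some $\sigma=\sigma(q,\gamma,a)>0$ we obtain
\[
(t-t')\,m_\psi(k+\eta,t)\le C\delta^\sigma\,m_\psi(k,t')\qquad\text{for }k\ge\eta,\ t'<t .
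\]
Fix an integer $n\ge3/\sigma$. Use this inequality $n$ times, with time steps $(t_1-s)/n$ and starting from $m_\psi(\eta,0)\le C\delta^{-2}$. We find $\int(\phi(s)-(n+1)\eta)_+\le C\delta$. Therefore
\begin{equation}\label{pair}
\int f(s)\phi(s)\le(n+1)\eta M+CL\delta\le C\delta^\gamma .
\end{equation}

\emph{Step 3: duality.} Since $f$ is bounded, $f$ and $\nabla_vf$ lie in $L^2(S_s)$. The energy estimate bounds $\nabla_v\phi$ in $L^2$ uniformly in $\e$. Test $\LL f=0$ with $\zeta\phi$, where $\zeta=\chi(v/R')$:
\begin{align*}
\Big[\int f\zeta\phi\Big]_s^{t_1}&=\int_s^{t_1}\!\!\int\zeta\big(f(E-E_\e)-(A-A_\e)\nabla_vf\big)\cdot\nabla_v\phi\\
&\quad+\int_s^{t_1}\!\!\int\big(\phi fE-\phi A\nabla_vf+fA_\e\nabla_v\phi\big)\cdot\nabla\zeta .
\end{align*}
For fixed $R'$, the first integral tends to zero as $\e\to0$. Indeed, $E_\e\to E$ in $L^2_{t,x}$ by \eqref{E2}, and $A_\e\to A$ boundedly a.e. The second integral is $O(1/R')$ uniformly in $\e$, by Proposition \ref{impulse}.

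Let $\e\to0$ and then $R'\to\infty$. By \eqref{pair}, $\int f(t_1)\varphi(x)\chi(\delta v)\le C\delta^\gamma$. The velocities $|v|\ge1/\delta$ carry mass at most $\delta M$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bound}]
By Proposition \ref{fbounded}, $f$ is bounded for $t>t_*/4$. On this interval, Proposition \ref{density}(iii) and \eqref{hls} give $E\in L^1L^7$.

Since $30/13<7/3$, Lemma \ref{dual} gives $\rho\in L^\infty L^{30/13}$ for $t>t_*/2$. By \eqref{hls}, $E\in L^\infty L^{10}$ there. A second application of Lemma \ref{dual} gives $\rho\in L^\infty(t_*,T;L^1\cap L^p)$ for some $p>3$. By \textbf{(H2)} and H\"older's inequality, $E$ is bounded on $(t_*,T)\times\R^3$. Each of these bounds has the stated dependence.
\end{proof}

\subsection{Harnack inequality, H\"older continuity and smoothness}

\begin{proof}[Proof of Theorem \ref{thm-harnack}]
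We use the main results of \cite{GIMV}. They concern weak solutions in $\mathcal Q_1(0)$ of
\[
Yg=\dv(A\nabla_vg)+b\cdot\nabla_vg,
\]
where $A$ satisfies \textbf{(H1)}, $|b|\le\Lambda$, $g\in L^\infty_tL^2_{x,v}\cap L^2_{t,x}H^1_v$ and $Yg\in L^2_{t,x}H^{-1}_v$. Such solutions are locally H\"older continuous. If they are non-negative, they satisfy the stated Harnack inequality with $r=1$ and $z_0=0$. The exponent and the constants depend only on $\lambda$ and $\Lambda$.

By Theorem \ref{thm-bound}, $f$, $\nabla_vf$ and $Ef$ lie in $L^2(S_{t_*})$, and $f$ is bounded. Hence
\[
g(t,x,v)=f(t_0+r^2t,\ x_0+r^2tv_0+r^3x,\ v_0+rv)
\]
is such a solution, with $|b|\le r\|E\|_\infty\le\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-smooth}]
Away from $t=0$, $E$ is bounded and $\rho\in L^\infty(L^1\cap L^3)$. Lemma \ref{duh} with $F=-Ef$ shows that
\begin{equation}\label{besov}
\|P_jf(t)\|_1\le C2^{-j\sigma}\qquad\text{uniformly for $t$ bounded away from }0,
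\end{equation}
with $\sigma=1/3$.

Assume \eqref{besov} for some $\sigma\ge1/3$. By H\"older's inequality, \eqref{hls} and Bernstein's inequality,
\[
\|(P_iE)f\|_1\le\|P_iE\|_{18/11}\|\rho\|_{18/7}\le C\|P_i\rho\|_{18/17}\le C2^{i/6}\|P_if\|_1 .
\]
Splitting $E$ at frequency $2^{j-3}$, we get
\[
\|P_j(Ef)\|_1\le C\|E\|_\infty\sum_{|i-j|\le3}\|P_if\|_1+C\sum_{i\ge j-3}\|(P_iE)f\|_1\le C2^{-j(\sigma-1/6)} .
\]
Lemma \ref{duh} now gives \eqref{besov} with $\sigma+1/6$ in place of $\sigma$. By induction, $f\in L^\infty(t_*,T;W^{n,1}(\R^6))$ for every $n$. The Sobolev embedding bounds all derivatives of $f$ and $\rho$, and \textbf{(H2)} then bounds those of $E$.

Finally, $\partial_tf$ is the divergence of a field in $L^\infty_tL^1_{x,v}$. By interpolation, $f$ is continuous in $t>0$ with values in every $W^{n,1}$. If $A$ and $\KK$ are continuous in $t$, then $E$ is continuous, and the equation shows that $\partial_tf$ is continuous.
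\end{proof}

\appendix

\section{Existence of weak solutions}\label{app-ex}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
Choose mollifications $A_n\to A$ a.e. Choose smooth, compactly supported kernels $\KK_n\to\KK$ a.e.\ with $|\KK_n|\le2\Lambda|x|^{-2}$. Choose non-negative data $f_{0,n}\in C_c^\infty$ converging to $f_0$ in $L^{3/2}$ and in $L^1$ with weight $1+|x|+|v|$.

The regularized force and all its spatial derivatives are bounded in terms of the mass. So the usual contraction argument gives smooth, rapidly decreasing solutions $f_n\ge0$ on $[0,T]$. Their mass is constant and their $L^{3/2}$ norm does not increase. They are weak solutions, and we let $I_n$ be the quantity defined in Proposition \ref{impulse}.

\emph{Uniform bounds.} We have $\int|x|f_n(t)\le C+TI_n$, and
\[
-f_n\log f_n\le(|x|+|v|)f_n+e^{-|x|-|v|}.
\]
The entropy identity therefore gives
\begin{equation}\label{entropy}
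4\lambda\int_{S_0}\big|\nabla_v\sqrt{f_n}\big|^2\le\int f_{0,n}\log f_{0,n}-\int f_n(T)\log f_n(T)\le C(1+I_n).
\end{equation}
Hence $\|\nabla_vf_n\|_1\le C(1+I_n)^{1/2}$. By \eqref{hls} and Proposition \ref{density}(i) with $\kappa=0$,
\[
\int_0^T\!\!\int\rho_n|E_n|\le C\int_0^T\|\rho_n\|_{3/2}^2\,dt\le CI_n^{2/3}.
\]
Testing the equation with $|v|$ gives
\[
\int|v|f_n(t)\le C+\int_0^T\!\!\int\rho_n|E_n|+\Lambda\|\nabla_vf_n\|_1 .
\]
Thus $I_n\le C(1+I_n^{2/3})$. So $I_n$ and the quantities in Definition \ref{def}(a) are bounded uniformly in $n$. The same estimates bound $\nabla_vf_n$ and $E_nf_n$ in $L^{3/2}(0,T;L^1)$.

\emph{Compactness.} Write the equation as
\[
(Y-\Delta_v)f_n=\dv\big((A_n-\mathbb I)\nabla_vf_n-E_nf_n\big).
\]
Lemma \ref{duh} gives $\|P_jf_n\|_{L^1(S_0)}\le C2^{-j/3}$. For fixed $j$, the functions $P_jf_n$ are bounded and equicontinuous in $(t,x,v)$, by the bounds on the fluxes. The moments in $x$ and $v$ give tightness. Hence a subsequence converges to some $f$ in $L^1(S_0)$ and a.e.

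It follows that $\rho_n\to\rho$ in $L^1$ and $E_n\to E$ in $L^1_{\rm loc}$. For $\beta$ as in (b), $\beta(f_n)\to\beta(f)$ boundedly a.e., and $\nabla_v\beta(f_n)\rightharpoonup\nabla_v\beta(f)$ in $L^2$. So the left-hand side of (b) passes to the limit. The right-hand side equals $\lambda|\nabla_v\widetilde\beta(f_n)|^2$, where $\widetilde\beta'=\sqrt{-\beta''}$, and is weakly lower semicontinuous. Thus $f$ is a weak solution.

The equicontinuity in time gives $f(t)\rightharpoonup f_0$ as $t\to0$. Since $\|f(t)\|_{3/2}\le\|f_0\|_{3/2}$, this convergence is strong in $L^{3/2}$.
\end{proof}

\section{Optimality of the exponent}\label{app-sharp}

Let $A=\mathbb I$ and $\KK=-x/(4\pi|x|^3)$, and write $E[g]=\KK*\rho[g]$. By \cite{B1,B2}, every non-negative datum in $C_c^\infty$ generates a global smooth solution whose force is bounded on bounded time intervals. Standard weighted estimates show that it decreases rapidly, together with its derivatives. For such a solution $h$, the energy
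\[
\mathcal E[h]=\frac12\int|v|^2h-\frac12\int|E[h]|^2
\]
satisfies $\mathcal E[h(t)]=\mathcal E[h(0)]+3t\|h(0)\|_1$.

\begin{lemma}\label{cluster}
There are $c>0$ and $0\le F\in C_c^\infty(\R^6)$ with the following property. For $0<R\le1$, the solution $h^R$ with datum $R^{-2}F(x/R,v)$ satisfies, for $t\in[0,T]$ and $p\ge1$,
\[
\|h^R(t)\|_\infty\ge cR^{-2},\qquad\int(1+|v|^2)h^R(t)\le CR,\qquad\|h^R(t)\|_p^p\le CR^{3-2p}.
\]
\end{lemma}

\begin{proof}
The potential energy is quadratic in $F$. So, multiplying any non-zero $F\ge0$ by a large constant, we can arrange that $\mathcal E[F]+3T\|F\|_1=-c_0<0$. The rescaling multiplies both the mass and the energy by $R$. Hence on $[0,T]$
\[
\int|v|^2h^R+2c_0R\le\|E[h^R]\|_2^2 .
\]
The classical interpolation inequality, obtained from \eqref{hls} and the $L^{5/3}$ bound on the density, gives
\[
\|E[h^R]\|_2^2\le C\|h^R\|_1^{7/6}\|h^R\|_\infty^{1/3}\Big(\int|v|^2h^R\Big)^{1/2}.
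\]
Together these yield
\[
\sqrt{2c_0R}\le\|E[h^R]\|_2\le CR^{7/6}\|h^R\|_\infty^{1/3},
\]
which is the first claim. The $L^p$ norms, $1\le p\le\infty$, do not increase in time. This gives the third claim and the bound $\|E[h^R]\|_2^2\le CR$. The second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
We choose points $y_j\in\R^3$ inductively. Let $h_j(t,x,v)=h^{2^{-j}}(t,x-y_j,v)$, and let $f^N$ be the solution with datum $\sum_{j=1}^Nh_j(0)$, with $f^0=0$. Put $g=f^{N-1}$ and $d=f^N-g-h_N$. Then $d(0)=0$ and
\[
Yd+E[f^N]\cdot\nabla_vd-\Delta_vd=-E[d]\cdot\nabla_v(g+h_N)-E[g]\cdot\nabla_vh_N-E[h_N]\cdot\nabla_vg .
\]
Consider the norm
\[
\|d\|_*=\|(1+|v|^2)d\|_1+\|(1+|v|^2)^2d\|_\infty ,
\]
which controls $\|E[d]\|_\infty$. The last two terms in the equation tend to zero in this norm as $|y_N|\to\infty$, uniformly on $[0,T]$. The weighted $L^1$ and $L^\infty$ estimates for the left-hand side give
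\[
\|d(t)\|_*\le C_N\int_0^t(1+\|d\|_*)\|d\|_*\,dt'+o(1),
\]
with $C_N$ independent of $y_N$. We can therefore choose $y_N$ so that $\|d(t)\|_*\le2^{-N}$ on $[0,T]$.

By Lemma \ref{cluster}, $f^N$ converges to a limit $f$, uniformly in $t$, in $L^1$ with weight $1+|v|^2$ and in $L^p$ for every $1\le p<3/2$. Moreover $f\ge h_j-1$ for every $j$. Hence $f(t)$ is unbounded for every $t\in[0,T]$.

It remains to check that $f$ is a solution. The function $\xi(x)=\min_j(|x-y_j|+j)$ is $1$-Lipschitz, $e^{-\xi}$ is integrable, and $\int\xi f^N(0)$ is bounded in $N$. So \eqref{entropy}, with $\xi$ in place of $|x|$, bounds $\nabla_v\sqrt{f^N}$ in $L^2(S_0)$. Condition (b) then passes to the limit as in Appendix \ref{app-ex}.
\end{proof}

\end{document}
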